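# Nearly exponentially many equilibria in the Thomson problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Coulomb energy of $N$ equal charges on the two-dimensional sphere has at least $\exp(N^{1-o(1)})$ pairwise non-congruent critical points. No condition on $N$ is needed and no symmetry is imposed. The equilibria consist of an almost uniform sea of charges pierced by many holes, each held open by a ring of charges.

## 1. Introduction

Systems of many interacting particles usually have far more equilibria than the topology of their configuration space requires. When the interaction is random, their number can be estimated by averaging. When it is deterministic and the particles are identical, lower bounds are much harder to obtain.

In this paper we study the oldest example, the Thomson problem [15]. For distinct $x_1,\dots,x_N\in S^2$, let
$$\mathcal E_N(x)=\sum_{i<j}\frac1{|x_i-x_j|}.$$
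Two configurations are *congruent* if they differ by an isometry and a relabelling. Let $\mathrm{Crt}_N\in\mathbb N\cup\{\infty\}$ be the number of congruence classes of critical points of $\mathcal E_N$.

Exponential growth has been expected since the computations of Erber and Hockney [8]. It is supported by Calef, Griffiths and Schulz [4] for local minima, and by Amore et al. [3] for local minima and for all critical points. Clément and Steinerberger [5] recently found $\exp(c\sqrt N)$ critical points for infinitely many $N$, on a flat torus and for Riesz exponents at least $5\log N$. They point out that they know no argument giving even $N^{10}$ for the classical problem. Our main result is the following.

**Theorem 1.1.** *For every $\delta>0$ and all sufficiently large $N$,*
$$\mathrm{Crt}_N\ge \exp(N^{1-\delta}).$$

**Remark 1.2.** The theorem gives the predicted lower bound on the scale of $\log\log \mathrm{Crt}_N$. It falls short of $e^{cN}$, which remains open. Our critical points are saddles, so we prove nothing about the number of local minima.

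**Remark 1.3.** The critical points are told apart by integers, namely the numbers of particles on their rings. The bound does not come from a continuous family.

The building block is a *bubble*: a dense ring of charges that keeps a disc free of the surrounding sea. The potential inside the disc is a well, which can hold further concentric rings. Their sizes label the bubble. A ring is unstable under changes of shape, so we maximize over these modes and minimize over everything else. The maximization becomes concave once the sea is transported along with the ring. Bubbles repel one another, which keeps them apart. We need no information on the microscopic structure of the sea.

We finish this introduction with some credits and a plan of the paper. Filaments and voids were seen numerically in planar central configurations by Izquierdo [10]. Eliminating concave directions by maximization is the saddle point reduction of Amann [2]. Combining one-particle moves with the maximum principle is classical for Fekete points; see Dahlberg [6]. The Fourier analysis of a ring goes back to Maxwell; see [12].

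In Section 2 we set up the min–max problem and prove Theorem 1.1 from three propositions. Section 3 studies a single bubble, and Section 4 the sea. The appendices contain the computations for rings and the construction of the transport.

## 2. Proof of Theorem 1.1

### 2.1. Scales and bubbles

Fix $0<\varepsilon<10^{-3}$. It suffices to find $\exp(N^{1-2\varepsilon})$ critical points. Set
$$\hbar=N^{-\varepsilon},\quad \Lambda=\log\frac1\hbar,\quad \kappa=\hbar^{1/20},\quad \tau=\kappa^2,\quad h=\Lambda^{-2},\quad n_1=\lfloor\Lambda^{10}\rfloor,\quad D=\lceil 2/\varepsilon\rceil .$$
Constants depend only on $\varepsilon$. We write $A\lesssim B$, or $A=\tilde O(B)$, if $|A|\le\Lambda^CB$. In particular $\log N\lesssim1$.

We give each particle the charge $\hbar$ and work on the sphere $S$ of area $N\hbar$. Let $L$ be its radius. Write $g(x)=1/|x|$, $U^\nu=g*\nu$ and $I(\nu)=\int U^\nu d\nu$. The inverse of $\nu\mapsto U^\nu$ on $S$ is
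$$\mathcal L\phi(x)=\frac1{4\pi^2}\,\mathrm{p.v.}\!\int\frac{\phi(x)-\phi(y)}{|x-y|^3}\,dy+\frac{\phi(x)}{4\pi L}.\tag{2.1}$$
In the plane the same formula holds without the last term.

A *frame* is an element of $SO(3)$. It determines a centre $X\in S$ and stereographic coordinates around $X$, in which $B(r)$ denotes the centred disc of radius $r$. In these coordinates, distances are multiplied by $\Omega(x)\Omega(y)$, where $\Omega=(1+|x|^2/4L^2)^{-1/2}$, and $\mathcal L$ becomes $\Omega^{-3}\mathcal L\,\Omega$. Since $L\ge\hbar^{-100}$, replacing the sphere by the plane changes each local quantity below by $O(\hbar^{10})$. We make this replacement without further comment.

A *type* is a list of positive integers $m_0,\dots,m_D$ whose charges $q_a=\hbar m_a$ satisfy
$$m_0=\big\lfloor\pi\sqrt{8/\Lambda}\,/\hbar\big\rfloor,\qquad 1\le\frac{q_a\Lambda}{8\pi\,64^{-a}}\le1.01\quad(1\le a\le D).$$
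Put $b_a=q_a^2\Lambda/2\pi$. Then $b_0\to4\pi$, while $b_a\asymp q_a\asymp\Lambda^{-1}$ for $a\geq1$.

A bubble of this type consists of the points
$$r_a\big(1+u_a(p)\big)\exp\Big(\mathrm i\big(\alpha_a+2\pi p/m_a+v_a(p)\big)\Big),\qquad 0\le a\le D,\quad p\in\mathbb Z/m_a .$$
Ring $0$ is the *wall*, and the others are the *inner rings*. The phases $\alpha_a$ are free. The radii satisfy $r_0\in[0.99,1.01]$ and $4^ar_a\in[0.9,1.1]$ for $a\ge1$. The real functions $u_a,v_a$ have mean zero, and $u_0$ has no Fourier modes $\ell=\pm1$. For $w=(u_a,v_a)_a$, put
$$\|w\|_s^2=\sum_a\sum_{-m_a/2<\ell\le m_a/2}|\ell|^{2s}\big(|\hat u_a(\ell)|^2+|\hat v_a(\ell)|^2\big),$$
with Fourier coefficients normalized as averages. Linear functionals of $w$ are measured in the norm dual to $\|\cdot\|_0$.

Split $w=w^++w^-$, where $w^-$ consists of the modes $|\ell|\ge2$ of the $u_a$. We require $\|w^\pm\|_2\le\tau$ and call $\xi=(r,\alpha,w)$ the *state* of the bubble. We write $\xi^0$ for $\xi$ with $w^-$ replaced by $0$.

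Let $\omega$ be the charge distribution of the bubble, $q$ its total charge and $E_\xi$ its Coulomb energy. To keep the sea out, we replace $U^\omega$ by
$$V=\chi U^\omega+10(1-\chi).$$
Here $\chi$ is a smooth radial cutoff at scale $h$, equal to $0$ on $B(r_0+h)$ and to $1$ outside $B(r_0+2h)$. The energy of the bubble in a planar sea of density $\sigma$ is
$$e(\xi,\sigma)=E_\xi+\sigma\int(V-U^\omega)+\min_{\nu\ge-\sigma}\Big\{\tfrac12I(\nu)+\int V\,d\nu\Big\}.\tag{2.2}$$

### 2.2. The min–max problem

Let $k=\lfloor L^2\kappa^6\rfloor$, so that $k\ge N^{1-2\varepsilon}$. Choose $k$ distinct types and place one bubble of each on $S$, with centres $X_j$ at mutual distances at least $1/\kappa$. The remaining particles $y_i$ are the *free charges*. Put $\mu_N=\hbar\sum_i\delta_{y_i}$ and
$$E=\sum_{i<i'}\frac{\hbar^2}{|y_i-y_{i'}|}+\sum_j\int V_j\,d\mu_N+\sum_{j<j'}\int U^{\omega_j}d\omega_{j'}+\sum_jE_{\xi_j}.$$
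This is the true energy whenever no free charge lies in a disc $B(r_0+2h)$.

Appendix B constructs a vector field $Y_{w^-}$ that depends linearly on the modes $2\le|\ell|\le n_1$ of $u_0$. On the circle of radius $r_0$ it equals the radial displacement given by these modes. Its support lies in a disc of fixed radius, and its $C^4$ norm is $\lesssim\|w^-\|_0$.

For $\mathbf w=(w_j^-)_j$, let $\Phi_{\mathbf w}$ be the diffeomorphism of $S$ equal to $\mathrm{id}+Y_{w_j^-}$ near each $X_j$ and to the identity elsewhere. Let $\mathbf p$ collect the frames, radii, phases and $w_j^+$. Define
$$G(\mathbf p,\tilde y)=\max_{\mathbf w}E\big(\mathbf p,\mathbf w,\Phi_{\mathbf w}\tilde y\big),\qquad W(\mathbf p)=\min_{\tilde y}G(\mathbf p,\tilde y).\tag{2.3}$$
The other bubbles raise the density of the sea near $X_j$ by approximately
$$\beta_j=\frac1{4\pi^2}\sum_{j'\ne j}\frac{\partial_\sigma e(\xi_{j'}^0,1)}{|X_j-X_{j'}|^3}.$$
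By the separation and part (i) below, $0\le\beta_j\le C\kappa^3$.

The theorem follows from three propositions, whose proofs are postponed.

**Proposition 2.1.** *The following hold uniformly in $\xi$ and in $|\sigma-1|\le\tau$.*

1. *$e=\dfrac{4\pi}{r_0}+\dfrac{4\pi}3r_0^3+o(1)$ and $\partial_\sigma e=\dfrac{8\pi}3r_0^3+o(1)$.*
2. *For $a\ge1$, we have $\partial_{r_a}e\le-\Lambda^{-2}$ at the smallest allowed $r_a$, and $\partial_{r_a}e\ge\Lambda^{-2}$ at the largest.*
3. *$|\nabla_we|\lesssim\tau$.*
4. *Let $F=\nabla_we+\tilde O(\kappa^4)$ be a linear functional. If $w^+$ minimizes $F$ on its ball and $w^-$ maximizes $F$ on its ball, then $\|w\|_2\lesssim\kappa^4$.*

**Proposition 2.2.** *Fix $\mathbf p$ and let $\tilde y$ minimize $G(\mathbf p,\cdot)$. Then the maximizer $\mathbf w$ in (2.3) is unique, and the resulting configuration has the following properties.*

1. *No free charge lies in a disc $B(r_0+3h)$. Every ball of radius $\hbar^{1/4}$ has $\mu_N$-mass $\lesssim\hbar^{1/2}$.*
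2. *With the free charges held fixed, the derivatives of $E$ in $w_j$ and in the inner radii of bubble $j$ equal those of $e(\xi_j,1+\beta_j)$, up to $\tilde O(\kappa^4)$.*

**Proposition 2.3.** *For each $j$,*
$$W(\mathbf p)=W^{(j)}+e(\xi_j^0,1+\beta_j)+\tilde O(\kappa^4),$$
*where $W^{(j)}$ depends on neither the frame nor the state of bubble $j$.*

*Proof of Theorem 1.1 assuming Propositions 2.1–2.3.* The function $G$ is continuous from a compact set to $(0,\infty]$. Let $(\mathbf p,\tilde y)$ minimize it. We first show that no constraint is active.

Suppose that $|X_j-X_{j'}|=1/\kappa$. Then $\beta_j\ge c\kappa^3$. The locations at distance at least $2/\kappa$ from all other centres fill most of $S$, and the average of $\beta_j$ over them is at most $Ck\kappa/L^2\le C\kappa^7$. By Propositions 2.3 and 2.1(1), moving bubble $j$ to a suitable such location lowers $W$ by $c\kappa^3-\tilde O(\kappa^4)>0$. This is impossible.

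Similarly, if a wall had radius $0.99$ or $1.01$, resetting it to $1$ would lower $W$ by a positive constant.

The maximizer $\mathbf w$ is unique. Hence, by Danskin's theorem [7], $G$ is differentiable at $(\mathbf p,\tilde y)$, with the same derivatives as $E$. In particular the force on each free charge vanishes, so all other derivatives may be computed with the free charges held fixed. Propositions 2.2(2) and 2.1(2) now show that the inner radii are interior. Proposition 2.1(4), applied to $F=\nabla_{w_j}E$, gives $\|w_j\|_2\lesssim\kappa^4=o(\tau)$.

Thus all derivatives of $E$ vanish. The states provide every displacement of the bubbles' particles except the two radial modes $\ell=\pm1$ of each wall. These are supplied by moving the centres. By Proposition 2.2(1), $E$ is the true energy near our configuration, which is therefore a critical point of $\mathcal E_N$.

It remains to count. The ball of radius $\hbar^{1/4}$ around a ring particle carries charge at least $c\hbar^{1/4}/\Lambda$. Around a free charge it carries $\lesssim\hbar^{1/2}$. So the congruence class determines which particles lie on rings. Grouping them by distance recovers the rings, the bubbles and the set of types.

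There are at least $\hbar^{-D}\Lambda^{-C}\ge3k$ types. Hence there are at least $\binom{3k}k\ge3^k$ sets of $k$ types, and they give pairwise non-congruent critical points. ∎

## 3. The energy of a single bubble

In this section we prove Proposition 2.1. We use the following standard facts about the obstacle problem [11, 13, 14].

Let $P$ be smooth and bounded on $S$, or on the plane and then bounded below by a positive constant near infinity. There is a least function $\phi\ge0$ such that $\mu=\mathcal L\phi+P\ge0$. It is continuous and minimizes $\frac12\int\phi\mathcal L\phi+\int P\phi$ over nonnegative functions. It vanishes on the support of $\mu$, and $\mu\le P_+$. The same holds in a disc, for functions vanishing outside it.

We also use the explicit function [9]
$$\psi_\rho(x)=-4\big(\rho^2-|x|^2\big)_+^{1/2}.$$
It satisfies $\mathcal L\psi_\rho=-1$ in $B(\rho)$ and $0\le\mathcal L\psi_\rho\le C(|x|/\rho-1)^{-1/2}$ outside. Comparison with $\psi_2$ gives the following stability property:

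**(S)** In the obstacle problem on $B(2)$, changing $P$ by at most $\delta$ changes $\phi$ by at most $8\delta$.

For $t\in[0,1]$ and $|\sigma-1|\le\tau$, let $\phi$ solve the planar problem with $P=\sigma-t\mathcal LV$. Put
$$\psi=\phi-tV,\qquad \nu_t=\mathcal L\psi,\qquad \mu=\sigma+\nu_t .$$
Then $\nu_t$ minimizes $\frac12I(\nu)+t\int Vd\nu$ over $\nu\ge-\sigma$. Note that $|\mathcal LV|\lesssim(1+|x|)^{-3}$.

We mark with a superscript $\circ$ the objects obtained at $t=1$ when the rings are replaced by uniformly charged circles. They are radial.

**Lemma 3.1.** *The function $\phi$ is supported in $\overline{B(2)}$, with $\phi\le C$ and $\mu\lesssim1$. For $t=1$ we have moreover*
$$\|\psi-\psi_{r_0}\|_\infty=o(1),\qquad \phi\ge q_0\ \text{ on }B(r_0+3h),\qquad \mu\le C_1\big(1+(|x|-r_0)^{-1/2}\big)\mathbf 1_{\{|x|>r_0\}} .$$
*The same holds for the radial objects.*

*Proof.* Let $\chi_1$ be a fixed cutoff equal to $1$ on $B(3/2)$ and supported in $B(2)$. Put $\bar\phi=V-(1-\chi_1)U^\omega$. Then $\bar\phi\geq0$ is supported in $B(2)$, and
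$$|\mathcal L\bar\phi-\mathcal LV|\le Cq_0(1+|x|)^{-3}.\tag{3.1}$$
Minimality gives $\phi\le t\bar\phi$. Also $\mu\le P_+\lesssim1$.

Now let $t=1$. Since $\sigma\psi_{r_0}\ge-V$, minimality gives $\psi\le\sigma\psi_{r_0}$. At distance $d\in[h,1]$ outside the wall,
$$U^\omega=\frac{q_0}{\pi r_0}\log\frac1d+O(q_0).$$
Take $\rho=r_0+1/\Lambda$. We have $\mathcal L\psi\ge-\sigma$ everywhere and $\psi\ge-U^\omega$ outside $B(\rho)$. By comparison,
$$\psi\ge\sigma\psi_\rho-\frac{q_0}{\pi r_0}\log\Lambda-O(q_0).$$
This proves the uniform convergence, and hence $\phi\ge5$ on $B(r_0+h)$.

For $r_0+h\le|x|\le r_0+3h$ we have $\psi_\rho=O(q_0)$ and $V\ge U^\omega\ge\frac{2q_0}{\pi r_0}\log\Lambda-O(q_0)$. Thus $\phi\ge cq_0\log\Lambda$ there.

Finally take $\rho=r_0+2h$. By comparison, $\psi+U^\omega-\sigma\psi_\rho\ge0$. This function vanishes on the support of $\mu$. Applying $\mathcal L$ there gives $\mu\le\sigma+\sigma\mathcal L\psi_\rho$, which is the last claim. ∎

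From now on in this section $t=1$. On $B(r_0+3h)$ we have $\mathcal L\psi=-\sigma$. Interior estimates therefore show that $\psi-\psi_{r_0}\to0$ in $C^3(B(1/2))$. Together with (S), they also give
$$\|\psi-\psi^\circ\|_\infty+\|\psi-\psi^\circ\|_{C^3(B(r_0+h))}\lesssim\|w\|_0+\hbar^{10}.\tag{3.2}$$
Here we used that, at distance at least $h$, a regular polygon and the corresponding circle have the same potential up to $O(\hbar^{10})$, with derivatives.

Since $\mu$ vanishes wherever $V\ne U^\omega$, we have
$$e=E_\xi+\tfrac12I(\nu_1)+\int\psi\,d\omega .\tag{3.3}$$
By the envelope theorem, $e$ is $C^1$ in $w$ and in the inner radii. Its derivatives are those of (3.3) with $\nu_1$ and $\psi$ held fixed.

The natural quadratic form on displacements $z=(z_a)_a$ is
$$\mathcal N(z)=\sum_aq_a^2\sum_\ell\Lambda_\ell\,\ell^2|\hat z_a(\ell)|^2,\qquad \Lambda_\ell=\begin{cases}\Lambda,&|\ell|\le n_1,\\1,&|\ell|>n_1.\end{cases}$$
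It satisfies $\|z\|_1^2\lesssim\mathcal N(z)$ and $\mathcal N(z)\ge c\|z_0\|_0^2+c\sum_{a\ge1}q_a\|z_a\|_0^2$. We call a quadratic form *negligible* if it is $o(\mathcal N(z))$.

The interaction of two rings $a\ne a'$ has Hessian $O(q_aq_{a'})(\|z_a\|_0^2+\|z_{a'}\|_0^2)$, so it is negligible.

Call a positive measure $\lambda$, on the plane or on $S$, *good* for a bubble if:

- **(G1)** it has no mass in $B(r_0+\frac52h)$;
- **(G2)** $\int_{0<|x-y|\le\rho}g(x-y)\,d\lambda(y)\lesssim\rho+\tau$ for all $x\in\operatorname{supp}\lambda$ and $\rho>0$, and its atoms are at most $\hbar$;
- **(G3)** $\int F\,d(\lambda-\mu^\circ)\lesssim\tau R^2\|F\|_{C^2}$ whenever $F$ is supported in $B(R)$ with $1\le R\le1/(2\kappa)$.

**Lemma 3.2.** *Let $\lambda$ be good. Consider the Coulomb energy of the bubble together with $(\mathrm{id}+Y_{w^-})_*\lambda$, omitting self-interactions of atoms. At every allowed $w$, its Hessian in $w^-$ is at most $-c\,\mathcal N$.*

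In the plane, this Hessian is understood as the absolutely convergent integral of the second derivatives of the pair energies; see Appendix B.

*Proof.* We first reduce to $w=0$ and $\lambda=\mu^\circ$. In direction $z$, the kernel for two points of $\lambda$ at distance $d$ is
$$K(x,y)=\nabla^2g(x-y)\big[Y_z(x)-Y_z(y)\big]\lesssim\|z\|_0^2\min(d^{-1},d^{-3}).$$
It vanishes unless one of the points lies in a fixed disc. By (G1), (G2) and Lemma A.1(b), setting $w=0$ costs $\tilde O(\tau)\|z\|_1^2$.

Cut off $K$ smoothly at $d\le\tau^{1/10}$ and outside $B(\tau^{-1/10})$. By (G2), this costs $\tilde O(\tau^{1/10})\|z\|_0^2$. Applying (G3) in each variable then replaces $\lambda$ by $\mu^\circ$ at a cost $\tilde O(\tau^{3/10})\|z\|_0^2$. By (G1), the interaction of the rings with $\lambda$ can be treated in the same way. All these errors are negligible.

Next consider the wall together with $\mu^\circ$. By symmetry this part is diagonal in the Fourier modes. For $u_0=\cos n\theta$ with $2\le n\le n_1$, the quadratic Taylor coefficient has three terms:

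- The wall contributes $\pi(2-n^2)/r_0+o(n^2)$, by Lemma A.1(a).
- The sea contributes at most $r_0^3(\pi+0.1)+o(1)$ if $n\le n_0$, and at most $n^2/10$ if $n>n_0$. This is Lemma B.1. For the finitely many $n\le n_0$ we use that $\mu^\circ-(1+\mathcal L\psi_{r_0})\to0$ weakly, with the uniform density bound of Lemma 3.1.
- The interaction of wall and sea contributes $O(q_0n^{3/2})$, by (B.1).

The sum is at most $-cn^2$.

For $n>n_1$ the sea does not move. The wall contributes at most $-cq_0^2n^2$ times the mean square of $u_0$. Its interaction with the sea contributes $O(q_0h^{-3/2})$ times the same quantity, which is negligible.

For an inner ring, the sea at rest adds $\frac12q_ar_a^2(\psi_{r_0}''(r_a)+o(1))\|u_a\|_0^2$. For $|\ell|\le n_1$, the coefficient of $|\hat u_a(\ell)|^2$ is therefore
$$\frac{b_a}{r_a}\Big(1+\frac{\vartheta_a}2-\frac{\ell^2}2+o(\ell^2)\Big),\qquad \vartheta_a=\frac{q_ar_a^3}{b_a}\,\frac{4r_0^2}{(r_0^2-r_a^2)^{3/2}}\in(0,1.6).\tag{3.4}$$
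For $|\ell|\ge2$ this is at most $-cb_a\ell^2$. For $|\ell|>n_1$, the bound $-cq_a^2\ell^2$ from Lemma A.1(a) dominates.

Finally, $\int|Y_z|^2d\mu^\circ\le C\|z_0\|_0^2$. So the motion of the sea against ring $a\ge1$ contributes $O(q_a)(\|z_0\|_0^2+\|z_0\|_0\|z_a\|_0)$, which is negligible. ∎

**Lemma 3.3.** *The function $e$ is strongly concave in $w^-$ and strongly convex in $w^+$, with modulus $c\,\mathcal N$.*

*Proof.* Fix $w$. By Lemma 3.1 and (3.2), the pullback of $\mu$ by $\mathrm{id}+Y_{w^-}$ is good. Its transports are competitors in (2.2) for nearby values of $w^-$. By Lemma 3.2, $e$ is thus touched from above at $w$ by a function with Hessian at most $-c\,\mathcal N$. This proves concavity.

For convexity, let $w'=w+sz$ with $z=z^+$, and mark the corresponding objects by primes. Formula (3.3) and the optimality of $\nu_1$ give
$$e'-e\ge E_{\xi'}-E_\xi+\int\psi\,d(\omega'-\omega)+\tfrac12I(\nu_1'-\nu_1)+\int U^{\omega'-\omega}d(\nu_1'-\nu_1).$$
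Smear each wall particle with a smooth radial bump of radius $h$ in $\mathbb R^3$, and each inner particle with one of radius $1/2$. Call the result $\bar\omega$. By Newton's theorem, the potential is unchanged on the support of $\nu_1'-\nu_1$. Completing the square, the last two terms are at least $-\frac12I(\bar\omega'-\bar\omega)$.

We claim that the $s^2$ coefficient of $I(\bar\omega'-\bar\omega)$ is negligible. By the triangle inequality it suffices to treat each ring, and the low and high modes of the wall, separately. We may also set $w=0$.

An inner ring gives $O(q_a^2)\|z_a\|_0^2$. The wall moves only tangentially. Its modes $|\ell|\le n_1$ give $O(q_0^2\log\Lambda)\|z_0\|_1^2$, because the smeared kernel has $L^1$ norm $O(\log(1/h))$ on the circle. Its higher modes give $O(q_0^2h^{-3})\|z_0\|_0^2$. All three are negligible.

By (3.2), the term $\int\psi\,d(\omega'-\omega)$ contributes only the positive terms $\vartheta_a$ of (3.4), up to a negligible form. By Lemma A.1, the Hessian of $E_\xi$ on the directions $z^+$ is at least $c\,\mathcal N$. For the modes $\ell=\pm1$ of an inner ring, this uses that $\frac12|\hat u|^2+|\hat v|^2-|\hat u||\hat v|$ is positive definite.

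So $e$ is touched from below at $w$ by a function with Hessian at least $c\,\mathcal N$. ∎

*Proof of Proposition 2.1.* (1) We have $E_\xi=4\pi/r_0+o(1)$ and $\int\psi\,d\omega=o(1)$. The measure $\nu_1$ has bounded total variation and equals $-\sigma$ on $B(r_0)$. Hence
$$\tfrac12I(\nu_1)=-\tfrac12\int\psi_{r_0}+o(1)=\tfrac{4\pi}3r_0^3+o(1).$$
The Lagrange multiplier of the constraint in (2.2) is $\phi$. Therefore
$$\partial_\sigma e=\int(V-U^\omega-\phi)=-\int_{B(2)}(\psi+U^\omega)=\tfrac{8\pi}3r_0^3+o(1).\tag{3.5}$$

(2) Differentiating (3.3) gives
$$\partial_{r_a}e=-\frac{b_a}{r_a^2}+\frac{4q_ar_a}{\sqrt{r_0^2-r_a^2}}+o(q_a).$$
We have $b_a/q_a\in[4,4.04]\cdot64^{-a}$ and $\sqrt{r_0^2-r_a^2}\in[0.95,1.01]$. So the derivative is at most $-cq_a$ at the left endpoint and at least $cq_a$ at the right one.

(3) Let $H$ be the Hessian at $w=0$ of the sum of the ring self-energies. A radial potential exerts no force on the nonzero modes of a regular polygon. Hence (3.2) and Lemma A.1(b) give
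$$\nabla_we=Hw+\tilde O\big(\|w\|_2^2+\|w\|_0+\hbar^{10}\big).\tag{3.6}$$
Since $|Hw|\lesssim\|w\|_2$, the claim follows.

(4) For $s=0,1$, let $z^{(s)}$ have Fourier coefficients $|\ell|^{2s}(\hat w^+-\hat w^-)$. By the Lagrange multiplier rule, $F$ is a nonpositive multiple of $\ell^4\hat w^+$ on the $+$ modes. On the $-$ modes it is a nonnegative multiple of $\ell^4\hat w^-$. Thus $F(z^{(s)})\le0$.

For $s=0$, Lemma 3.3 and (3.6) give
$$c\,\mathcal N(w)\le\big(\nabla e(w)-\nabla e(0)\big)(w^+-w^-)\le\tilde O(\kappa^4)\|w\|_0 .$$
So $\|w\|_1\lesssim\kappa^4$.

For $s=1$, Lemma A.1(a) gives $Hw(z^{(1)})\ge c\Lambda^{-2}\|w\|_2^2-\tilde O(\|w\|_1\|w\|_2)$. With (3.6), we conclude that $\|w\|_2\lesssim\|w\|_1+\tau^2+\kappa^4\lesssim\kappa^4$. ∎

## 4. The sea of free charges

In this section we prove Propositions 2.2 and 2.3. We allow one bubble $j_0$ to have *strength* $t\in[0,1]$. This means that its interactions with the free charges and with the other bubbles are multiplied by $t$. Write $t_{j_0}=t$, and $t_j=1$ otherwise.

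**Lemma 4.1.** *For any allowed frames and states, there are a measure $\mu$ on $S$, a constant $c_0$ and a continuous $\phi\ge0$ such that*
$$U^\mu+\sum_jt_jV_j=c_0+\phi,\qquad \phi=0\ \text{ on }\operatorname{supp}\mu .$$
*The measure $\mu$ has the mass of $\mu_N$ and density $\lesssim1$. For each bubble of strength one, $\mu$ satisfies (G3) and $\phi\ge q_0/2$ on $B(r_0+3h)$.*

*Suppose that all bubbles other than $j$ have strength one. Let $V',\omega'$ belong to any state of bubble $j$ with the same $r_0$. Then*
$$\int V'\,d\Big(\mu+\sum_{j'\ne j}\omega_{j'}\Big)=4\pi Lq+(1+\beta_j)\int(V'-U^{\omega'})+\int V'd\nu_{t_j}+\tilde O(\kappa^4),\tag{4.1}$$
*where $\nu_{t_j}$ is the planar solution for $\xi_j$ and $\sigma=1+\beta_j$. The same error bound holds for first derivatives in $w'$ and in the inner radii.*

*Proof.* For $\sigma\in[0.9,1.1]$, solve the obstacle problem on $S$ with $P=\sigma-\sum t_j\mathcal LV_j$. This gives the stated identity with $c_0=4\pi L\sigma$. By (3.1), $\phi\le\sum t_j\bar\phi_j$. So $\phi=\sum\phi_j$, where $\phi_j$ is bounded and supported in the disc $\overline{B(2)}$ around $X_j$.

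Put $\phi_j^*=\phi_j-t_j(V_j-U^{\omega_j})$. It has the same support property and bounded $L^1$ norm. We have
$$\mu+\sum_jt_j\omega_j=\sigma+\sum_j\mathcal L\phi_j^*.\tag{4.2}$$
Integrate (4.2) over $S$. By continuity in $\sigma$, the mass of $\mu$ is correct for some $\sigma$, and then $4\pi L(\sigma-1)=O(k/L^2+1/L)=O(\kappa^6)$.

The function $\phi_j$ solves the obstacle problem on $B(2)$ with $\sigma$ replaced by
$$\sigma_j(x)=\sigma+\sum_{j'\ne j}\mathcal L\phi_{j'}^*(x)=\sigma-\frac1{4\pi^2}\sum_{j'\ne j}\int\frac{\phi^*_{j'}(y)}{|x-y|^3}\,dy .$$
On $B(1/2\kappa)$ this is $1+O(\kappa^3)$. By (S), each $\phi_j$ is within $O(\kappa^3)$ of the planar solution with $\sigma=1$. Lemma 3.1 and (3.2) now give the lower bound on $\phi$. They also give (G3), since $\|\mathcal LF\|_{L^1}\le CR^2\|F\|_{C^2}$.

If $t_{j'}=1$, then (3.5) and (S) give $-\int\phi_{j'}^*=\partial_\sigma e(\xi_{j'}^0,1)+\tilde O(\tau)$. Under the hypothesis of (4.1), it follows that $\sigma_j=1+\beta_j+\tilde O(\kappa^4)$ in $C^2(B(2))$. So $\phi_j$ is within $\tilde O(\kappa^4)$ of the planar solution with $\sigma=1+\beta_j$.

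By (4.2) and the symmetry of $\mathcal L$, the left side of (4.1) is exactly
$$4\pi L\sigma q+\int(V'-U^{\omega'})\,\sigma_j+\int(\phi_j-t_jV_j)\,\mathcal LV' .$$
This proves (4.1). It also proves the differentiated version, because $\sigma_j$ and $\phi_j$ do not depend on the primed state. ∎

The next lemma compares $\mu_N$ with $\mu$ for arbitrary distinct points $y_i$. Put
$$f=U^{\mu_N}-U^\mu,\qquad f_i=f-\hbar\,g(\cdot-y_i).$$
Let $x_*$ minimize $f+\phi$ on $S$, with minimum $f_*$. Define
$$\eta=\hbar^{1/2}+\max_i\big(f_i(y_i)+\phi(y_i)-f_*\big)_+ .$$
Thus $\eta$ is small if little is gained by moving any one free charge to $x_*$.

**Lemma 4.2.** *For all $\rho>0$ and all $i$,*
$$\sum_{|y_{i'}-x_*|\le\rho}\frac{\hbar}{|y_{i'}-x_*|}\lesssim\rho,\qquad \phi(y_i)+\sum_{0<|y_{i'}-y_i|\le\rho}\frac{\hbar}{|y_{i'}-y_i|}\lesssim\eta+\rho .\tag{4.3}$$
*If $\eta\le1$, then for smooth $F$,*
$$\int F\,d(\mu_N-\mu)\lesssim\eta\Big(\|\mathcal LF\|_{L^1}+\int_S\sup_{|y-x|\le2\eta}|\nabla F(y)|\,dx\Big).\tag{4.4}$$

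*Proof.* The function $f$ is superharmonic in $\mathbb R^3\setminus\operatorname{supp}\mu$, vanishes at infinity and has mean zero on $S$. On $\operatorname{supp}\mu$ it is at least $f_*$. The minimum principle gives $f_*\le0$ and $f\ge f_*$ on $\mathbb R^3$.

For $x\in S$, let $x^\rho=(1+\rho/L)x$. On $S$, the kernel $g(x-y)-g(x^\rho-y)$ is nonnegative and has integral at most $4\pi\rho$. It is at least $\frac14g(x-y)$ when $|x-y|\le\rho$. Since $\mu\lesssim1$, the two bounds in (4.3) follow from
$$f(x_*)-f(x_*^\rho)\le0,\qquad \phi(y_i)+f_i(y_i)-f_i(y_i^\rho)\le\eta+\hbar/\rho .$$
For the second bound it suffices to take $\rho\ge\hbar^{1/2}$.

In particular, every ball of radius $\rho\ge\eta$ has $\mu_N$-mass $\lesssim\rho^2$. Spread each free charge uniformly over a cap of radius $\eta$. Call the result $\bar\mu_N$, and put $\bar f=U^{\bar\mu_N}-U^\mu$.

Let $x$ lie in the cap around $y_i$. After spreading, the charges within $3\eta$ of $y_i$ contribute $\lesssim\eta$ to the potential at $x$. For any other charge $y_{i'}$, the contribution differs from $\hbar\,g(y_i-y_{i'})$ by at most $C\hbar\eta|y_i-y_{i'}|^{-2}$. These differences sum to $\tilde O(\eta)$. Moreover, $U^\mu$ varies by $\tilde O(\eta)$ over a cap. Thus $\bar f\le f_*+\tilde O(\eta)$ on $\operatorname{supp}\bar\mu_N$.

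The function $\bar f$ is subharmonic off this set and has mean zero on $S$. Hence $0\le\sup\bar f\le f_*+\tilde O(\eta)$. Averaging $f\ge f_*$ over caps gives $\bar f\ge f_*-\tilde O(\eta)$. Together these show $\|\bar f\|_\infty\lesssim\eta$.

Finally, $\int F\,d(\bar\mu_N-\mu)=\int\bar f\,\mathcal LF$. Undoing the spreading gives (4.4). ∎

*Proof of Proposition 2.2.* We treat at the same time the variant $G^t$ of $G$ in which bubble $j_0$ has strength $t$ and $w_{j_0}^-$ is frozen at $0$. For $G^t$, the exclusion in (1) is claimed for the bubbles of strength one, and (2) is claimed for $t=1$.

**Step 1: a rough estimate.** Apply Lemmas 4.1 and 4.2 with $\mathbf w=0$ and $y=\tilde y$. Let $\Delta(\mathbf w)$ be the change in $E(\mathbf p,\mathbf w,\Phi_{\mathbf w}\tilde y)$ when $\tilde y_i$ is replaced by $x_*$. Minimality of $\tilde y$ gives $\max_{\mathbf w}\Delta\ge0$. On the other hand,
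$$\Delta(0)\le\hbar\big(f_*-f_i(\tilde y_i)-\phi(\tilde y_i)\big).\tag{4.5}$$

Applying $\Phi_{\mathbf w}$ changes the kernel $g$ at distance $d$ by $\lesssim\tau\min(d^{-1},d^{-2})$. The external potential felt by a free charge changes by $\lesssim\tau$. Summing over dyadic distances with (4.3), we get
$$|\Delta(\mathbf w)-\Delta(0)|\lesssim\hbar\tau(1+\eta).$$
Hence $\eta\lesssim\tau(1+\eta)$, that is, $\eta\lesssim\tau$.

**Step 2: concavity.** By Step 1 and Lemmas 4.1 and 4.2, the measure $\hbar\sum\delta_{\tilde y_i}$ is good for every bubble of strength one. Lemma 3.2 therefore controls the diagonal blocks of the Hessian in $\mathbf w$.

All terms involving two bubbles at distance $d$ are $\lesssim d^{-3}(\|z_j\|_0^2+\|z_{j'}\|_0^2)$. They sum to $\tilde O(\kappa^3)\sum_j\|z_j\|_0^2$. So $\mathbf w\mapsto E(\mathbf p,\mathbf w,\Phi_{\mathbf w}\tilde y)$ is strongly concave. Its maximizer $\mathbf w_*$ is unique, and
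$$E(\mathbf w)\le E(\mathbf w_*)-\Lambda^{-C}\|\mathbf w-\mathbf w_*\|^2,\qquad \|\mathbf w\|^2=\sum_j\|w_j^-\|_0^2.\tag{4.6}$$

**Step 3: a sharp estimate.** Now apply Lemmas 4.1 and 4.2 with $\mathbf w=\mathbf w_*$ and $y=\Phi_{\mathbf w_*}\tilde y$. Replace $\tilde y_i$ by $\Phi_{\mathbf w_*}^{-1}x_*$, and define $\Delta$ as before.

By (4.3) at $x_*$ and by Step 1, the derivative of $\Delta$ in $w_j^-$ is
$$\lesssim\hbar\big((1+|x_*-X_j|)^{-2}+(1+|y_i-X_j|)^{-2}\big).$$
So $\Delta$ has Lipschitz constant $\lesssim\hbar$ for the norm in (4.6). Minimality of $\tilde y$ and (4.6) then give $\Delta(\mathbf w_*)\ge-\tilde O(\hbar^2)$. The analogue of (4.5) yields $\eta\lesssim\hbar^{1/2}=\kappa^{10}$.

Part (1) now follows from (4.3) and the lower bound on $\phi$.

The function $V'$ and its derivatives in the state satisfy $|\mathcal LF|\lesssim(1+d)^{-3}$ and $|\nabla F|\lesssim(1+d)^{-2}$, where $d$ is the distance to $X_j$. By (4.4), formula (4.1) and its differentiated version therefore hold with $\mu_N$ in place of $\mu$. Add $E_{\xi'}$ and differentiate at $\xi'=\xi_j$. Comparing with (2.2) gives part (2). ∎

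*Proof of Proposition 2.3.* Take $j_0=j$ and put $W_t=\min_{\tilde y}G^t$. This is a Lipschitz function of $t$. The quantity $W_0-E_{\xi_j^0}$ depends on neither the frame nor the state of bubble $j$.

Let $\tilde y$ be a minimizer for $G^t$. The function $s\mapsto G^s(\mathbf p,\tilde y)$ touches $W_s$ from above at $s=t$. It is differentiable there, because the maximizer is unique. Hence, for almost every $t$, the discrete version of (4.1) gives
$$\frac{dW_t}{dt}=4\pi Lq+(1+\beta_j)\int(V_j-U^{\omega_j})+\int V_j\,d\nu_t+\tilde O(\kappa^4).$$
The integral $\int V_j\,d\nu_t$ is the $t$-derivative of $\min_\nu\{\frac12I(\nu)+t\int V_jd\nu\}$. Integrating in $t$, we obtain
$$W_1=\big(W_0-E_{\xi_j^0}+4\pi Lq\big)+e(\xi_j^0,1+\beta_j)+\tilde O(\kappa^4).$$

It remains to release $w_j^-$. Clearly $W\ge W_1$. For the reverse inequality, let $\tilde y$ minimize $G^1$, with maximizer $\mathbf w_*$. By Step 2 above, $E$ is concave in all of $\mathbf w$, including $w_j^-$.

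By Danskin's theorem, the forces on the free charges vanish at $\mathbf w_*$. So Propositions 2.2(2) and 2.1(3) give $|\nabla_{w_j^-}E|\lesssim\tau$ there. The other components of $\mathbf w_*$ are already optimal. Bounding $E$ by its tangent plane at $\mathbf w_*$, we get
$$W\le G(\mathbf p,\tilde y)\le W_1+\tilde O(\tau^2).$$
Since $\tau^2=\kappa^4$, the proof is complete. ∎

## Appendix A. Computations for a single ring

Let $E^{\rm ring}(w)$ be the Coulomb energy of one ring. We drop the index $a$.

**Lemma A.1.** *We have $E^{\rm ring}=(1+o(1))\,b/r$ and $\nabla E^{\rm ring}(0)=0$. Moreover:*

*(a) The quadratic Taylor term at $w=0$ is diagonal in $\ell$. For $1\le|\ell|\le n_1$, its $\ell$-th term is*
$$\frac br\Big[\Big(1-\frac{\ell^2}2\Big)|\hat u|^2+\ell^2|\hat v|^2+\operatorname{Re}\big(\mathrm i\ell\,\overline{\hat u}\,\hat v\big)+o(\ell^2)\big(|\hat u|^2+|\hat v|^2\big)\Big].$$
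*For every $\ell$, it has the form*
$$-A_\ell|\hat u|^2+A_\ell'|\hat v|^2+O(q^2\Lambda)\big(|\hat u|^2+|\ell||\hat u||\hat v|\big),\qquad cq^2\ell^2\le A_\ell,A'_\ell\le Cq^2\Lambda\ell^2 .$$

*(b) Let $H(w)$ be the Hessian. Then*
$$\big(H(w)-H(0)\big)[z]\lesssim\|w\|_2\|z\|_1^2,\qquad |\nabla E^{\rm ring}(w)-H(0)w|\lesssim\|w\|_2^2 .$$

*Proof.* Put $\theta_s=2\pi s/m$ for $-m/2<s\le m/2$, and let $J(\theta)=1/|2\sin(\theta/2)|$. Consider two particles whose unperturbed angles differ by $\theta$, with displacements $(u,v)$ and $(u',v')$. Their energy is
$$\frac{\hbar^2}r\Big[(u'-u)^2+(1+u)(1+u')\,J(\theta+v'-v)^{-2}\Big]^{-1/2}.$$
Its quadratic term is $\hbar^2/r$ times
$$-\tfrac12J^3(u'-u)^2+\tfrac18J\,(3u^2+2uu'+3u'^2)+\tfrac12J''(v'-v)^2-\tfrac12J'(u+u')(v'-v).$$
Also $\frac12\hbar^2m\sum_{s\ne0}J(\theta_s)=\frac{q^2}{2\pi}(\log m+O(1))$ and $\log m\sim\Lambda$. This gives the value of the energy. The gradient at $0$ vanishes on mean-zero displacements by symmetry.

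For $|\ell|\le n_1$, the angles $|\theta|\ge1/(n_1\Lambda)$ contribute $O(q^2\ell^2\log\Lambda)$. For the remaining angles, replace $e^{\mathrm i\ell\theta}-1$ by $\mathrm i\ell\theta$ and $J$ by $1/|\theta|$. This gives the first formula in (a).

For the second formula, let $A_\ell$ and $A_\ell'$ be the contributions of $J^3$ and $J''$. Both kernels are positive, and nearest neighbours alone give the lower bounds. The upper bounds follow from $|e^{\mathrm i\ell\theta}-1|\le|\ell\theta|$.

For (b), put $D_sw(p)=(w(p+s)-w(p))/\theta_s$. Fourier series give
$$\|w\|_\infty+\|D_sw\|_\infty\le C\|w\|_2,\qquad \|D_sz\|_0\le\|z\|_1,\qquad \|D_sw-D_{-s}w\|_0\le|\theta_s|\,\|w\|_2 .$$
The pair energy is $\hbar^2|\theta_s|^{-1}$ times a smooth function of $(\theta_s,w,D_sw)$. This proves the first bound in (b).

The force on particle $p$ has the form
$$\hbar^2\sum_{s\neq0}\frac{\operatorname{sgn}s}{\theta_s^2}\,\Psi\big(\theta_s,w(p),D_sw(p)\big)$$
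with $\Psi$ smooth. Subtract the part of $\Psi$ that is affine in its last two arguments. The remainders at $s$ and $-s$ differ by at most
$$C\|w\|_2\big(|\theta_s|\,\|w\|_2+|D_sw(p)-D_{-s}w(p)|\big).$$
Since $\hbar\sum_{s\ne0}|\theta_s|^{-1}\lesssim1$, the second bound follows. ∎

## Appendix B. The transport fields

For a planar measure $\mu$ and a smooth compactly supported field $Y$, put
$$Q_\mu(Y)=\frac14\iint\nabla^2g(x-y)\big[Y(x)-Y(y)\big]\,d\mu(x)\,d\mu(y).$$
For the measures considered here, this is the coefficient of $s^2$ in $\frac12I\big((\mathrm{id}+sY)_*\mu-\sigma\big)$. Indeed, the uniform background exerts no force, since $\nabla U^{\mathbf 1_{B(R)}}\to0$ locally uniformly as $R\to\infty$.

Let $\mu_*=1+\mathcal L\psi_1$ be the density of a sea with an empty unit disc. It is smooth and positive outside the closed disc.

**Lemma B.1.** *There are a constant $n_0$ and smooth fields*
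$$Y_n=a_n(r)\cos n\theta\,e_r+\tilde a_n(r)\sin n\theta\,e_\theta\qquad(n\ge2)$$
*with the following properties. They are uniformly bounded, are supported in a common disc, satisfy $\|Y_n\|_{C^4}\le Cn^4$, and equal $\cos n\theta\,e_r$ on the unit circle. Moreover:*

1. *For $n\le n_0$, we have $Q_{\mu_*}(Y_n)\le\pi+0.1$.*
2. *For $n>n_0$, we have $|Q_\mu(r_0Y_n(\cdot/r_0))|\le n^2/10$ for every $\mu$ satisfying the density bound of Lemma 3.1.*

*Proof.* We start with large $n$. Take $Y_n=\chi_0(n(r-1))\cos n\theta\,e_r$, where $\chi_0$ is a fixed bump function with $\chi_0(0)=1$. The density bound gives $\mu(B(x,\rho))\le C(\rho^{3/2}+\rho^2)$. Hence the dilated field $Y$ satisfies
$$\sup_x\int\frac{|Y(x)-Y(y)|^2}{|x-y|^3}\,d\mu(y)\le Cn^{3/2}.\tag{B.1}$$
The support of $Y$ has $\mu$-mass $O(n^{-1/2})$, so $|Q_\mu(Y)|\le Cn$. This fixes $n_0$. After enlarging $C$, the bound (B.1) also holds for the finitely many fields constructed next.

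Let $2\le n\le n_0$. Start with any field $Y$ of the required form, and put $\Phi_s=\mathrm{id}+sY$ and $J_s=\det\nabla\Phi_s$. The pullback of the form $\int\phi\mathcal L\phi$ is
$$\frac1{8\pi^2}\iint\frac{(\phi(x)-\phi(y))^2}{|\Phi_sx-\Phi_sy|^3}\,J_s(x)J_s(y)\,dx\,dy .$$
For small $s$, it is a coercive bounded form on $\dot H^{1/2}(\mathbb R^2)$ and depends smoothly on $s$ in operator norm. The same is therefore true of its dual form $I_s(\nu)=I((\Phi_s)_*\nu)$ on $\dot H^{-1/2}$.

Let $\mathcal K$ be the closure of $C_c^\infty(\{|x|>1\})$ in $\dot H^{-1/2}$. On $\mathcal K$, consider
$$F_s(\zeta)=\tfrac12I_s(\mu_*+\zeta-J_s).$$
At $s=0$ the minimizer is $0$, since $\psi_1$ vanishes outside the disc. So the minimizer of $F_s$ is $s\zeta_1+O(s^2)$. By linearity in $Y$ and symmetry, $\zeta_1$ has angular dependence $\cos n\theta$.

By duality,
$$\min_{\mathcal K}F_s=\sup\Big\{-\int\phi-\tfrac12\int\phi\mathcal L\phi\ :\ \phi=0\text{ outside }\Phi_s(B(1))\Big\}.$$
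Symmetric decreasing rearrangement does not increase the $\dot H^{1/2}$ norm [1]. So this supremum is at most its value for the disc of the same area. For a disc of radius $\rho$, that value is $-\frac12\int\psi_\rho=\frac{4\pi}3\rho^3$. The area of $\Phi_s(B(1))$ is $\pi(1+s^2/2)$. Hence
$$\min_{\mathcal K}F_s\le\tfrac{4\pi}3+\pi s^2+O(s^4).$$

Choose $\zeta'\in C_c^\infty(\{|x|>1\})$ with angular dependence $\cos n\theta$ and $I(\zeta'-\zeta_1)\le0.2$. Integrating in $\theta$, write $\zeta'=-\operatorname{div}(\mu_*Y')$, where $Y'$ is tangential and compactly supported outside the closed unit disc. Put $Y_n=Y+Y'$. Then
$$(\mathrm{id}+sY_n)_*\mu_*=(\Phi_s)_*\big(\mu_*+s\zeta'+O(s^2)\big),$$
with the error in $\mathcal K$. Therefore
$$\tfrac12I\big((\mathrm{id}+sY_n)_*\mu_*-1\big)\le\min_{\mathcal K}F_s+0.1s^2+O(|s|^3).$$
At $s=0$ the left side equals $4\pi/3$. Comparing second-order terms gives part (1). ∎

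We can now define the field used in Section 2. Expand the radial displacement of the wall as $u_0=\sum_nc_n\cos n(\theta-\theta_n)$, where $\theta=\alpha_0+2\pi p/m_0$. Let $\mathcal R_n$ be the rotation by $\theta_n$, and set
$$Y_{w^-}(x)=\sum_{2\le n\le n_1}c_n\,r_0\,\mathcal R_nY_n\big(\mathcal R_n^{-1}x/r_0\big).$$
This field is linear in $w^-$, and $\|Y_{w^-}\|_{C^4}\lesssim\|w^-\|_0$ because $n_1\lesssim1$.
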